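\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title{Hard wall asymptotics and entropic repulsion\\ for random domino tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
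\maketitle

\begin{abstract}
We study a uniformly random domino tiling whose height function is required to stay above a flat wall. On the $2N\times 2N$ board, with the wall placed under a macroscopic set $D$, the probability of this event is
\[
\exp\Big(-\tfrac{1}{\pi}\capa(D)\log^2N+o(\log^2N)\Big).
\]
We also prove that the wall pushes the surface up to the height $(\frac{\sqrt2}{\pi}+o(1))\log N$. This second statement holds for simply connected regions of any shape with flat boundary values. These are the counterparts, for a rough integer-valued surface, of the theorems of Bolthausen, Deuschel and Giacomin on the Gaussian free field. The proof combines a differential identity for the generating function of the dimer process with a mixing property of the uniform spanning tree.
\end{abstract}

\section{Introduction}
Let $V\subset\Z^2$ be a finite set such that the unit squares centred at its points form a topological disc which can be tiled by dominoes. We call $V$ a \emph{region}, identify its tilings with its perfect matchings, and choose one of them uniformly at random. A vertex $(x_1,x_2)$ is black if $x_1+x_2$ is even and white otherwise. Edges are oriented from white to black, and $n_e\in\{0,1\}$ indicates whether $e$ belongs to the matching. The height function lives on the faces of $\Z^2$ with a corner in $V$, and satisfies
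\begin{equation}\label{height}
h(\text{face to the right of }e)-h(\text{face to the left of }e)=n_e-\tfrac14
\end{equation}
for each edge $e$ with an endpoint in $V$. (Thurston's height function \cite{Th} is $4h$.) A face is \emph{interior} if its four corners lie in $V$, and is a \emph{boundary} face otherwise. The additive constant is chosen so that $h$ is deterministic on the boundary faces, and integer on the faces $[0,1]^2+2\Z^2$. Given a set of faces $W$ and a level $H\in\R$, consider the event
\begin{equation}\label{wall}
\Omega(W,H)=\{h(f)\ge H\text{ for all }f\in W\}.
\end{equation}
Our aim is to find the probability of \eqref{wall} in a large region, and the height of the surface conditioned on it. This is the problem of entropic repulsion \cite{BEF,Vel}.

\medskip For Gaussian surfaces the answer is known. Let $\varphi$ be the discrete Gaussian free field on $\{1,\ldots,L-1\}^2$ with zero boundary values and density proportional to $\exp(-\frac\pi2\sum_{x\sim y}(\varphi_x-\varphi_y)^2)$. Bolthausen, Deuschel and Giacomin \cite{BDG} proved, for regular $D\Subset(0,1)^2$, that
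\begin{equation}\label{BDG}
\log\PP(\varphi\ge0\text{ on }LD)\sim-\frac1\pi\capa(D)\log^2L,\qquad L\to\infty,
\end{equation}
where the capacity is defined in \eqref{cap} below. They also showed that the conditioned field has height $(\frac{\sqrt2}{\pi}+o(1))\log L$ in $LD$. Higher dimensions had been treated in \cite{BDZ}.

\medskip Outside the Gaussian case the picture is incomplete. For real-valued fields with a uniformly convex interaction, Deuschel and Giacomin \cite{DG} found the orders $\log^2L$ and $\log L$, with different constants in the upper and lower bounds. The maximum of these fields has since been determined \cite{BW,SWZ}. For integer-valued surfaces, precise results such as \cite{CLMST} concern low temperatures, where the surface is rigid and contour methods apply. To our knowledge, neither the constant in \eqref{BDG} nor the height of the conditioned surface was known for tilings, or for another integer-valued surface in its rough phase.

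\medskip The existing limit theorems for tilings do not reach the event \eqref{wall}. Convergence to the Gaussian free field \cite{Ken01,BLR,Huang} describes events of probability of order one, and the variational principle \cite{CKP} describes events of probability $e^{-cN^2}$. The hard wall lies between these two regimes, and it involves all length scales down to the lattice spacing.

\subsection{Main results}
Throughout the paper,
\[
\m=\frac{\sqrt2}{\pi},\qquad V_N=\{1,\ldots,2N\}^2,\qquad L=2N+1 .
\]
We call $V_N$ the \emph{board}. On it we take $h=0$ on the face $[0,1]^2$, so that $|h|\le\frac14$ on the boundary faces. We regard $h$ as a piecewise constant function on $\Lambda=[0,L]^2$, and write $\la h,g\ra=L^{-2}\int_\Lambda h(x)g(x/L)\,dx$. For compact $D\subset(0,1)^2$, let
\begin{equation}\label{cap}
\capa(D)=\inf\Big\{\int|\nabla u|^2:\ u\in C_c^\infty((0,1)^2),\ u\ge1\text{ on }D\Big\},
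\end{equation}
and let $u_D\in H^1_0((0,1)^2)$ be the associated equilibrium potential. The capacity of an open set is the supremum of the capacities of its compact subsets.

\begin{theorem}\label{thm1}
Let $D\subset(0,1)^2$ be a compact set which has the same positive capacity as its interior, for instance the closure of a Lipschitz domain. Let $H_N/\log N\to\theta\in(-\m,\infty)$, and let $\Omega_N$ be the event that $h\ge H_N$ on all faces of the board which meet $LD$. As $N\to\infty$,
\begin{equation}\label{main1}
\PP(\Omega_N)=\exp\Big(-\frac\pi2(\m+\theta)^2\capa(D)\log^2N+o(\log^2N)\Big).
\end{equation}
Moreover, for every $g\in C_c^\infty((0,1)^2)$,
\begin{equation}\label{main1b}
\frac{\la h,g\ra}{\log N}\to(\m+\theta)\int u_D\,g\qquad\text{in probability under }\PP(\,\cdot\,|\Omega_N).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
For each $N$, let $V\subset V_N$ be a region, $W$ a set of faces of $V$, and $H_N\in\R$. Assume that $H_N=o(\log N)$, that the boundary values of $h$ are bounded above by $o(\log N)$, and that $\Omega(W,H_N)\ne\emptyset$. Let $f_N$ be a face such that all faces within distance $n_N$ of $f_N$ are interior faces of $V$ and belong to $W$, where $\log n_N/\log N\to1$. Then, as $N\to\infty$,
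\begin{equation}\label{main2}
\frac{h(f_N)}{\log N}\to\frac{\sqrt2}{\pi}\qquad\text{in probability under }\PP(\,\cdot\,|\Omega(W,H_N)).
\end{equation}
\end{theorem}

For $\theta=0$ the exponent in \eqref{main1} is $-\frac1\pi\capa(D)\log^2N$, as in \eqref{BDG}. In Thurston's normalization the limit in \eqref{main2} is $4\sqrt2/\pi$. Theorem \ref{thm2} asks for no regularity of the boundary of $V$, and the wall may cover the whole region. Both theorems give the leading order only, and we prove \eqref{main1} only on the board.

\subsection{Background and applications of Theorems \ref{thm1} and \ref{thm2}}

\paragraph{Thinning.} Remove each dimer $e$ independently with probability $s_e$. The probability that no dimer is left is $\E\prod_es_e^{n_e}$, and this generating function makes sense for all $s_e>0$. Charlier \cite{Ch} studied the same object for the sine process, with piecewise constant $s$. He differentiates its logarithm in the thinning parameters, expresses the derivative through a resolvent, approximates the resolvent uniformly by a parametrix, and integrates starting from $s\equiv1$. This yields the exponential moments of the counting function.

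We carry this method over to two dimensions, where the height function takes the place of the counting function. The global parametrix of \cite{Ch} is built from the function $\prod_j(z-x_j)^{\beta_j}$, $\beta_j\in i\R$. Ours is built from unimodular factors $e^{\pm i\phi}$. No local parametrices are needed, because $h$ is Lipschitz. The closest earlier work on dimers is that of Dub\'edat \cite{Dub}, who varied the determinants of perturbed Kasteleyn operators and compared their inverses with continuous kernels. Here we need perturbations whose size grows like $\log N$, which act on all scales at once, and which extend to the boundary.

\paragraph{Conditioning.} We follow the general plan of \cite{BDG}. A tilt of the measure gives the lower bound in \eqref{main1}. For the upper bound, one shows that most small boxes contain a point lying $\m\log N$ below the local average. This must fail with probability much smaller than $e^{-\log^2N}$. In \cite{BDG} such a bound comes from the decomposition of a Gaussian field into independent pieces. Tilings have no such decomposition, and we use instead that the \emph{unoriented} edges of Temperley's spanning tree mix uniformly in the boundary condition.

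\paragraph{Tilings with their minimum on the boundary.} Take a sequence of regions with bounded boundary values, and condition $h$ to attain its minimum on the boundary (assuming that this is possible). By Theorem \ref{thm2}, the height at a face at distance of order $N$ from the boundary is $(\m+o(1))\log N$, whatever the shape of the region.

\paragraph{Lower tail of the maximum.} A quarter turn of the board changes $h$ into $-h$. Hence \eqref{main1} gives, for $t<\m$,
\[
\log\PP\Big(\max_{LD}h\le t\log N\Big)\sim-\frac\pi2(\m-t)^2\capa(D)\log^2N .
\]

\paragraph{Outline.} Section \ref{s:model} introduces the Kasteleyn operator on a torus, and Section \ref{s:diff} contains the differential identity. The inverse of the perturbed operator is analysed in Section \ref{s:analysis}, and the identity is integrated in Section \ref{s:int}. Section \ref{s:low} is about low points. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s:p1} and \ref{s:p2}. Two estimates on spanning trees are placed in the appendix. We write $\ell=\log N$, and $N$ is always large. Except in Section \ref{s:p2}, we work on the board.

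\section{Model operator}\label{s:model}
Let $\T=\R^2/2L\Z^2$, with distance $|x-y|$, and put $\la x\ra=1+|x|$. Let $\sigma$ range over the four maps $(x_1,x_2)\mapsto(\pm x_1,\pm x_2)$, and let $\sgn\sigma$ be the determinant. A function on $\T$ is \emph{odd} if $\phi\circ\sigma=(\sgn\sigma)\phi$ for all $\sigma$. Odd functions are determined by their restriction to $\Lambda$. We write $\dd(x)$ for the distance from $x\in\Lambda$ to $\partial\Lambda$.

For a white vertex $w$ and a black vertex $b$ of $\T$, let $K(w,b)$ be $1$ if they are horizontal neighbours, $i$ if they are vertical neighbours, and $0$ otherwise. To a symbol $\hat k$ on $\R^2/2\pi\Z^2$ we associate the convolution kernel
\begin{equation}\label{kernel}
k(x,y)=k(x-y)=\frac1{4L^2}\sum_{\xi\in\frac\pi L\Z^2/2\pi\Z^2}e^{i\xi\cdot(x-y)}\hat k(\xi).
\end{equation}
The symbol of $K$ is $\hat K=2\cos\xi_1+2i\cos\xi_2$, whose zero set is $\mathcal Z=\{(\pm\frac\pi2,\pm\frac\pi2)\}$. Since $L$ is odd, the points $\xi$ in \eqref{kernel} are at distance at least $\frac{\pi}{2L}$ from $\mathcal Z$. So $K$ has an inverse $G$, with symbol $\hat G=1/\hat K$. We say that $\hat k$ has \emph{order} $p$ if $|\partial^\gamma\hat k|\le C_\gamma\operatorname{dist}(\xi,\mathcal Z)^{p-|\gamma|}$ for all $\gamma$.

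\begin{lemma}\label{l:kernel}
If $\hat k$ has order $p\in\{-1,0,1\}$, then $|k(x)|\le C\la x\ra^{-2-p}$. For $|x|\le1$, replacing the sum in \eqref{kernel} by $\int\frac{d\xi}{4\pi^2}$ changes $k(x)$ by $\bigO(1/L)$.
\end{lemma}
\begin{proof}
Split $\hat k$ smoothly into pieces supported at distance of order $2^{-j}$ from $\mathcal Z$. By integration by parts, the $j$-th piece has Fourier coefficients $\bigO(2^{-j(2+p)}(1+2^{-j}|x|)^{-10})$ on $\Z^2$. Only the pieces with $2^{-j}\ge c/L$ contribute to \eqref{kernel}, and by Poisson summation they contribute the $2L\Z^2$-periodization of these coefficients. Summing over $j$ gives the first claim. For $|x|\le1$, the omitted pieces and the nonzero periods both add up to $\bigO(1/L)$.
\end{proof}

We separate the zeros of $\hat K$ into two pairs by setting
\[
\hat\chi_\pm=\tfrac12(1\pm\sin\xi_1\sin\xi_2),\qquad \hat G_\pm=\hat\chi_\pm\hat G .
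\]
The operators $\chi_\pm$ have finite range and preserve colours, $\chi_++\chi_-=I$, and $|G_\pm(x)|\le C\la x\ra^{-1}$. The function $(\sin\xi_1\mp\sin\xi_2)\hat\chi_\pm$ vanishes to second order at all four points of $\mathcal Z$. Therefore
\begin{equation}\label{cancel}
(\partial_1\hat K\pm i\partial_2\hat K)\,\hat G_\pm=-2(\sin\xi_1\mp\sin\xi_2)\,\hat G_\pm\quad\text{has order }1 .
\end{equation}

\section{Differential identity}\label{s:diff}
Let $p_e=\E n_e$ and $\bar h=h-\E h$. The function $\bar h$ vanishes on the boundary faces, and we extend it to an odd function on $\T$. For a real, smooth and odd function $\phi$, define
\[
A_e(\phi)=\int_e(-\partial_2\phi\,dx_1+\partial_1\phi\,dx_2),\qquad X(\phi)=-\int_\Lambda\bar h\,\Delta\phi,\qquad F(\phi)=\E e^{X(\phi)} .
\]
Stokes' formula on each face and \eqref{height} give $X(\phi)=\sum_eA_e(\phi)(n_e-p_e)$, where the sum is over the edges of the board. Thus $F(\phi)$ is the centred generating function with parameters $s_e=e^{A_e(\phi)}$. Let $\PP_\phi$ be the measure with density $e^{X(\phi)}/F(\phi)$, and let $p_e^\phi=\E_\phi n_e$. Then
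\begin{equation}\label{diffid}
\partial_\tau\log F(\phi+\tau\psi)=\sum_eA_e(\psi)\big(p_e^{\phi+\tau\psi}-p_e\big).
\end{equation}

Put $K_\phi(w,b)=K(w,b)e^{A_{wb}(\phi)}$ on $\T$. Because $\phi$ is odd, the numbers $A_e(\phi)$ are invariant under the maps $\sigma$. Hence $K_\phi$ commutes with them, and its restriction to odd functions is the Kasteleyn matrix of the board with weights $s_e$. By \cite{Kas,Ken97}, the probability of an edge $wb$ is the product of the $(w,b)$ entry of this matrix and the $(b,w)$ entry of its inverse. So if $K_\phi$ has an inverse $T$ on $\T$, then
\begin{equation}\label{images}
p^\phi_{wb}=K_\phi(w,b)\sum_\sigma\sgn\sigma\;T(b,\sigma w).
\end{equation}

\begin{lemma}\label{l:mean}
There is a constant $C$ such that $|\E h|\le C$ on all faces of all boards.
\end{lemma}
\begin{proof}
The kernel $G$ is even in each coordinate. By \eqref{images} with $\phi=0$, the edge joining $(x,y)$ and $(x+1,y)$ has probability
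\[
G(1,0)-G(2x+1,0)-G(1,2y)+G(2x+1,2y).
\]
The mean height is an alternating sum over $y$ of these numbers minus $\frac14$. The first two terms do not depend on $y$, so it suffices to show that $\sum_{y'}|G(x',y')|\le C$ for odd $x'$. The symbol $(1+e^{2i\xi_1})\hat G$ has order $0$, whence $|G(x'+2,y')+G(x',y')|\le C\la y'\ra^{-2}$. Taking $x'=-1$ and then using induction, we get $|G(x',y')|\le C|x'|\la y'\ra^{-2}$ for odd $x'$. We use this for $|y'|>|x'|$, and the bound $C/|x'|$ for $|y'|\le|x'|$.
\end{proof}

\section{Asymptotic analysis of $K_\phi^{-1}$}\label{s:analysis}
The size of $\phi$ is measured by a function $\rho:\T\to[1,L]$. We assume that
\begin{itemize}
\item $\rho$ is $1$-Lipschitz and invariant under the maps $\sigma$;
\item $\Sigma:=\sum_x\rho(x)^{-7/3}\le c_0$, where the sum is over the vertices of $\T$ and $c_0$ is a small absolute constant.
\end{itemize}
A real, smooth and odd function $\phi$ is called \emph{$\rho$-regular} if $|\nabla\phi|\le\rho^{-1}$ and $|\nabla^2\phi|\le\rho^{-2}$. In this section $\phi$ is a sum of two $\rho$-regular functions, and all constants are absolute.

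\subsection{Global parametrix}
Define
\[
S=e^{-i\phi}G_+e^{i\phi}+e^{i\phi}G_-e^{-i\phi},\qquad R=K_\phi S-I .
\]
Since $\phi$ is real, $|S(b,w)|\le C\la b-w\ra^{-1}$. At a given vertex we write
\[
a=\nabla\phi,\qquad \alpha=(-a_2,a_1),\qquad u_\pm=\alpha\mp ia=\mp i(a_1\mp ia_2)\,(1,\pm i).
\]
By Taylor's formula, the conjugated operators $K_\pm=e^{\pm i\phi}K_\phi e^{\mp i\phi}$ satisfy
\[
K_\pm(y,b)=K(y,b)\big(1+u_\pm(y)\cdot(b-y)+\bigO(\rho(y)^{-2})\big).
\]
For constant $u$, the kernel $K(y,b)\,u\cdot(b-y)$ has symbol $-iu\cdot\nabla\hat K$. Hence \eqref{cancel} and Lemma \ref{l:kernel} give
\[
K_\pm G_\pm(y,w)=\chi_\pm(y,w)+M_\pm(y,w)+\bigO\big(\rho(y)^{-2}\la y-w\ra^{-1}\big).
\]
Here $M_\pm(y,w)$ is the kernel of the symbol $-i(u_\pm(y)\cdot\nabla\hat K)\hat G_\pm$ at $y-w$, and $|M_\pm(y,w)|\le C\rho(y)^{-1}\la y-w\ra^{-3}$. Now $K_\phi S=\sum_\pm e^{\mp i\phi}K_\pm G_\pm e^{\pm i\phi}$ and $\chi_++\chi_-=I$, so
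\begin{equation}\label{Rbound}
|R(y,w)|\le\frac{C}{\rho(y)\la y-w\ra^{3}}+\frac{C}{\rho(y)^2\la y-w\ra}.
\end{equation}
For $|y-w|\le\rho(w)/2$ we may also expand the phases and freeze $a$ at $w$. This gives
\begin{equation}\label{freeze}
R(y,w)=R_1(y-w)+\bigO\big(\rho(w)^{-2}\la y-w\ra^{-1}\big),\qquad
\hat R_1=\sum_\pm\big(\pm a\cdot\nabla\hat\chi_\pm-i(u_\pm\cdot\nabla\hat K)\hat G_\pm\big),
\end{equation}
with $a=\nabla\phi(w)$ and $|R_1(x)|\le C\rho(w)^{-1}\la x\ra^{-3}$.

\subsection{Small norm problem}
\begin{lemma}\label{l:small}
If $c_0$ is small enough, then $K_\phi$ is invertible, and $T=K_\phi^{-1}$ satisfies
\begin{equation}\label{Tbound}
|T(b,w)|\le C\la b-w\ra^{-1},\qquad|T(b,w)-G(b,w)|\le C\rho(w)^{-1}.
\end{equation}
If $b$ and $w$ are neighbours, then
\begin{equation}\label{Tdiag}
T(b,w)=S(b,w)-(GR_1)(b-w)+\bigO(\rho(w)^{-4/3}).
\end{equation}
\end{lemma}
\begin{proof}
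Let $\|U\|=\max_{b,w}\la b-w\ra|U(b,w)|$. By \eqref{Rbound} and the triangle inequality,
\[
\la b-w\ra\sum_y\frac{|R(y,w)|}{\la b-y\ra}\le C\sum_y\Big(\frac1{\la b-y\ra}+\frac1{\la y-w\ra}\Big)\frac1{\rho(y)}\Big(\frac1{\la y-w\ra}+\frac1{\rho(y)}\Big).
\]
The function $\la\cdot\ra^{-1}$ has bounded $\ell^3$ norm and $\sum\rho^{-3}\le c_0$. By H\"older's inequality, the right-hand side is at most $Cc_0^{1/3}\le\frac12$. Thus $\|UR\|\le\frac12\|U\|$ for every matrix $U$. It follows that $T=S\sum_{n\ge0}(-R)^n$ is the inverse of $K_\phi$, that $\|T\|\le C$, and that $T=S-TR$.

Write $\rho=\rho(w)$. The second bound in \eqref{Tbound} follows from the first if $|b-w|>\rho/4$, so let $|b-w|\le\rho/4$. By \eqref{Rbound} and H\"older's inequality,
\begin{equation}\label{far}
\sum_{|y-w|>\rho/2}\frac{|R(y,w)|}{\la b-y\ra}\le C\sum_{|y-w|>\rho/2}\Big(\frac1{|y-w|^4}+\frac1{\rho(y)^2|y-w|^2}\Big)\le C\rho^{-4/3}.
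\end{equation}
For the other $y$ we have $\rho(y)\ge\rho/2$, and the corresponding sum is $\bigO(\rho^{-1})$. So $TR(b,w)=\bigO(\rho^{-1})$. Also $(S-G)(b,w)=\bigO(\rho^{-1})$, because $|\phi(b)-\phi(w)|\le C|b-w|/\rho$. This proves \eqref{Tbound}.

For \eqref{Tdiag}, write $T=S-GR+(G-T)R$. In both products, the terms with $|y-w|>\rho/2$ are bounded by \eqref{far}. The other terms of $(G-T)R$ add up to $\bigO(\rho^{-2})$, by \eqref{Rbound} and \eqref{Tbound}. The other terms of $GR$ add up to $GR_1+\bigO(\rho^{-2}\log(2\rho))$, by \eqref{freeze}.
\end{proof}

\section{Asymptotics for the generating function}\label{s:int}
\subsection{Asymptotics for the edge probabilities}
\begin{lemma}\label{l:edge}
Under the assumptions of Section \ref{s:analysis}, every edge $e=wb$ of the board satisfies
\[
p_e^\phi=p_e+\frac{A_e(\phi)}{\pi}+\bigO\Big(\frac1{\rho(w)^{4/3}}+\frac1{\rho(w)+\dd(w)}\Big).
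\]
\end{lemma}
\begin{proof}
We subtract from \eqref{images} its value at $\phi=0$. If $\sigma$ is not the identity, then $|b-\sigma w|\ge\dd(w)$, and by \eqref{Tbound} the corresponding term is $\bigO(\min(\rho(w)^{-1},\dd(w)^{-1}))$.

For the remaining term, let $v=b-w$. We insert \eqref{Tdiag} and expand $e^{A_e}$ and the phases in $S$ to first order. Up to $\bigO(\rho(w)^{-4/3})$, the result is
\begin{equation}\label{linear}
K(w,b)\Big(\sum_\pm(u_\pm\cdot v)\,G_\pm(v)-(GR_1)(v)\Big).
\end{equation}
Since $\nabla\hat G=-\hat G^2\nabla\hat K$ and $\nabla\hat\chi_++\nabla\hat\chi_-=0$, formula \eqref{freeze} gives $\hat G\hat R_1=i\sum_\pm u_\pm\cdot\nabla\hat G_\pm$ off $\mathcal Z$. By Lemma \ref{l:kernel} and $\rho\le L$, \eqref{linear} is equal, up to $\bigO(\rho(w)^{-2})$, to
\begin{equation}\label{stokes}
-iK(w,b)\sum_\pm\int u_\pm\cdot\nabla\big(e^{i\xi\cdot v}\hat G_\pm(\xi)\big)\frac{d\xi}{4\pi^2},
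\end{equation}
where the derivatives are taken pointwise.

We now regard $a$ and $v$ as complex numbers, so that $u_+\cdot\nabla=-2i\bar a\,\bar\partial$ with $\bar\partial=\frac12(\partial_1+i\partial_2)$. Let $\xi^0=(\frac\pi2,\frac\pi2)$. At $\xi=\pm\xi^0+\eta$ we have $\hat G_+=\mp\frac1{2(\eta_1+i\eta_2)}+\bigO(1)$, and $\hat G_+$ is bounded near the two other points of $\mathcal Z$. Stokes' formula on the complement of small discs around $\mathcal Z$ gives
\[
\int\bar\partial\big(e^{i\xi\cdot v}\hat G_+\big)\frac{d\xi}{4\pi^2}=\frac{i}{4\pi}\sin(\xi^0\cdot v).
\]
For each of the four values of $v$ we have $K(w,b)\sin(\xi^0\cdot v)=v$. So the $+$ term in \eqref{stokes} is $-\frac{i}{2\pi}\bar av$. The same computation at $\pm(\frac\pi2,-\frac\pi2)$ shows that the $-$ term is $\frac{i}{2\pi}a\bar v$. Their sum is $\frac1\pi\alpha\cdot v=\frac1\pi A_e(\phi)+\bigO(\rho(w)^{-2})$.
\end{proof}

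\subsection{Integration of the differential identity}
Let $\cE(\phi,\psi)=\int_\Lambda\nabla\phi\cdot\nabla\psi$ and $\cE(\psi)=\cE(\psi,\psi)$. We use the same notation for functions on the unit square. Let $|\nabla\psi|^*(x)$ be the maximum of $|\nabla\psi|$ within distance $2$ of $x$.

\begin{proposition}\label{p:gen}
If $\rho$ is as in Section \ref{s:analysis} and $\phi,\psi$ are $\rho$-regular, then
\[
\log\frac{F(\phi+\psi)}{F(\phi)}=\frac{\cE(\phi,\psi)}{\pi}+\frac{\cE(\psi)}{2\pi}+\bigO(\Sigma+\mathcal B),\qquad
\mathcal B:=\sum_{x\in V_N}\frac{|\nabla\psi|^*(x)}{\rho(x)+\dd(x)} .
\]
\end{proposition}
\begin{proof}
Let $\phi_\tau=\phi+\tau\psi$ with $\tau\in[0,1]$. By Lemma \ref{l:edge}, the right-hand side of \eqref{diffid} equals $\frac1\pi\sum_eA_e(\psi)A_e(\phi_\tau)+\bigO(\Sigma+\mathcal B)$. The horizontal and the vertical edges give Riemann sums for $\int\partial_2\psi\,\partial_2\phi_\tau$ and $\int\partial_1\psi\,\partial_1\phi_\tau$. The error is $\bigO(\rho^{-3})$ per edge, and $\bigO(\mathcal B)$ for the strip along $\partial\Lambda$. It remains to integrate over $\tau$.
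\end{proof}

We need two families of test functions. For a smooth odd function $v$ on $\R^2/2\Z^2$, let $v_L=\ell\,v(\cdot/L)$, so that $X(v_L)=\ell\la\bar h,-\Delta v\ra$.

Next, fix a smooth radial probability density $\varrho$ supported in the unit disc. Put $\varrho_s=s^{-2}\varrho(\cdot/s)$, $h_s=h*\varrho_s$ and $\bar h_s=\bar h*\varrho_s$. For $x\in\Lambda$ and $1\le s\le L/\ell$, let $\psi_{x,s}$ be the odd solution on $\T$ of
\[
-\Delta\psi_{x,s}=\sum_\sigma\sgn\sigma\;\varrho_s(\cdot-\sigma x).
\]
Then $X(\psi_{x,s})=\bar h_s(x)$ and $\cE(\phi,\psi_{x,s})=(\phi*\varrho_s)(x)$. The Green function of $\T$ is a function of $z/L$ whose only singularity is $-\frac1{2\pi}\log|z/L|$. Therefore
\begin{equation}\label{cov}
\cE(\psi_{x,s},\psi_{y,s'})=\frac1{2\pi}\sum_\sigma\sgn\sigma\,\log\frac{L}{\max(s,s',|x-\sigma y|)}+\bigO(1),
\end{equation}
and for $z\in\Lambda$, with $d_x=s+\dd(x)$,
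\begin{equation}\label{grad}
|\nabla^2\psi_{x,s}(z)|\le\frac{C}{(s+|z-x|)^2},\qquad|\nabla\psi_{x,s}(z)|\le\frac{C}{s+|z-x|}\cdot\frac{d_x}{d_x+|z-x|}.
\end{equation}
The last factor comes from grouping the points $\sigma x$ in two pairs, each with opposite signs and mutual distance $2\dd(x)$. For $y=x$, the term of $\sigma=-I$ in \eqref{cov} is dominated by that of either reflection, so $\cE(\psi_{x,s})\le\frac1{2\pi}\log\frac Ls+C$. Finally, if $s\le s'<\dd(x)$, then Newton's theorem shows that $\psi_{x,s}-\psi_{x,s'}$ vanishes in $\Lambda$ outside the disc of radius $s'$ around $x$.

\begin{corollary}\label{c:three}
Fix $M,\kappa,\delta>0$ and $\lambda\in\R$. The following estimates are uniform for $\|v\|_{C^2}\le M$.
\begin{itemize}
\item[(a)] $\log F(v_L)=\frac{\ell^2}{2\pi}\cE(v)+\bigO(\ell\log\ell)$.
\item[(b)] There is a constant $s_*$ such that, for all $x\in\Lambda$ and $s_*\le s\le L/\ell$,
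\[
\log\E_{v_L}e^{\lambda\bar h_s(x)}\le\frac{\lambda\ell}{\pi}v(x/L)+\frac{\lambda^2}{4\pi^2}\log\frac Ls+\bigO((\log\ell)^2).
\]
\item[(c)] Let $\psi$ be a linear combination, with coefficients in $[-M,M]$, of at most $M$ functions $\psi_{x,s}-\psi_{x,s'}$ with $\dd(x)\ge\kappa L$ and $s,s'\in[N^\delta,N^{1-\delta}]$. Then $\log F(\psi)=\frac1{2\pi}\cE(\psi)+o(1)$, uniformly in $\psi$.
\end{itemize}
\end{corollary}
\begin{proof}
We apply Proposition \ref{p:gen}. In each case $\rho$ is defined on $\Lambda$ and extended by reflection, and $c>0$ is small enough to make the test functions $\rho$-regular.

(a) Take $\phi=0$ and $\rho=cL/\ell$. Then $\Sigma=o(1)$ and $\mathcal B=\bigO(\ell\log\ell)$.

(b) Take $\phi=v_L$, $\psi=\lambda\psi_{x,s}$ and $\rho(z)=c\min(L/\ell,s+|z-x|)$. Then $\Sigma\le Cs^{-1/3}+o(1)\le c_0$ if $s_*$ is large. We have $2(s+|z-x|+\dd(z))\ge d_x+|z-x|$, so \eqref{grad} gives
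\[
\mathcal B\le C\sum_z\frac{d_x}{\la z-x\ra(d_x+|z-x|)^2}+C\sum_z\frac1{\la z-x\ra(L/\ell+\dd(z))}.
\]
The first sum is bounded. The second is $\bigO((\log\ell)^2)$, as one sees by splitting dyadically in $\dd(z)$ and using $\sum_{\dd(z)\le t}\la z-x\ra^{-1}\le Ct\log\ell$ for $t\ge L/\ell$. Lastly, $\cE(v_L,\psi_{x,s})=\ell v(x/L)+\bigO(1)$.

(c) Take $\phi=0$, and let $\rho/c$ be $N^\delta$ plus the distance to the set of centres $x$. Then $\Sigma=\bigO(N^{-\delta/3})$. Since $\psi$ is supported within distance $N^{1-\delta}$ of the centres, $\mathcal B=\bigO(N^{-\delta})$.
\end{proof}

By \eqref{height} and Lemma \ref{l:mean}, $|h-\bar h_{s_*}|$ is bounded by a deterministic constant. Part (b) with $\lambda=-2\pi^2(\m+\epsilon)$ thus shows that, under $\PP_{v_L}$, the height at $x$ is below $(\frac1\pi v(x/L)-\m-\epsilon)\ell$ with probability at most $N^{-\pi^2(\m+\epsilon)^2+o(1)}$. Since $\pi^2\m^2=2$, a union bound over the faces gives, for each $\epsilon>0$,
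\begin{equation}\label{floor}
\PP_{v_L}\Big(h(x)\ge\big(\tfrac1\pi v(x/L)-\m-\epsilon\big)\ell\ \text{ for all }x\in\Lambda\Big)\to1 .
\end{equation}
Part (b) with $v=0$ and small $\pm\lambda$, together with Jensen's inequality, also gives
\begin{equation}\label{L1}
\max_f\E|h(f)|=o(\ell).
\end{equation}

\section{Analysis of the low points}\label{s:low}
Let $r=N/\ell^2$, and let $Q_s(x)$ be the closed square with centre $x$ and side $2s$. Define
\[
\depth(x)=h_r(x)-\min_{Q_r(x)}h\ \ge0 .
\]

\subsection{One box}
The next proof is a truncated second moment argument, in the form used in \cite{Kis,Ber}.

\begin{lemma}\label{l:depth}
For $\kappa,\epsilon>0$, we have $\PP(\depth(x)\ge(\m-\epsilon)\ell)\to1$, uniformly for $\dd(x)\ge\kappa L$.
\end{lemma}
\begin{proof}
Fix a small $\delta>0$ and an integer $J\ge4/\delta$. For $0\le j\le J$ and $y\in Q_{r/2}(x)$, put
\[
\tau_j=\frac jJ(1-2\delta),\qquad s_j=N^{1-\delta-\tau_j},\qquad S_j(y)=\sqrt2\,\pi\big(\bar h_{s_0}(y)-\bar h_{s_j}(y)\big).
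\]
By Corollary \ref{c:three}(c), the joint exponential moments of a bounded number of these variables agree, up to a factor $1+o(1)$, with those of a centred Gaussian family. By \eqref{cov}, the Gaussian covariance of $S_i(y)$ and $S_j(y')$ is
\begin{equation}\label{tree}
\ell\min(\tau_i,\tau_j,q)+\bigO(1),\qquad q=\frac1\ell\log_+\frac{s_0}{|y-y'|}.
\end{equation}
It is exactly zero if $|y-y'|>2s_0$, because the test functions then have disjoint supports. Define
\[
Z(y)=\frac{e^{2S_J(y)}}{\E e^{2S_J(y)}},\qquad\mathcal G(y)=\Big\{|S_j(y)-2\tau_j\ell|\le\frac{\delta\ell}4\ \text{ for all }j\Big\},
\]
and let $Y$ be the average of $Z(y)1_{\mathcal G(y)}$ over $y\in Q_{r/2}(x)$. By \eqref{tree}, $\E[Z(y)e^{\pm\lambda(S_j(y)-2\tau_j\ell)}]\le Ce^{\lambda^2\ell/2}$. Taking $\lambda=\delta/4$, we find $\E[Z(y)1_{\mathcal G(y)}]\to1$, and so $\E Y\to1$.

We turn to $\E Y^2$. If $|y-y'|>2s_0$, then $\E Z(y)Z(y')=1+o(1)$. Otherwise, let $j$ be the first index with $\tau_j\ge q$, or $j=J$ if there is none. On $\mathcal G(y')$ we have
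\[
e^{2S_J(y')}\le N^{4\tau_j+\delta/2}\,e^{2(S_J-S_j)(y')} .
\]
By \eqref{tree}, the Gaussian covariance of $(S_J-S_j)(y')$ and $S_J(y)$ is bounded. Hence
\[
\E\big[Z(y)Z(y')1_{\mathcal G(y')}\big]\le CN^{4\tau_j+\delta/2}\,N^{2(\tau_J-\tau_j)}\,N^{-2\tau_J}=CN^{2\tau_j+\delta/2}.
\]
The pairs with a given $j$ make up a proportion at most $C\ell^4N^{-2\delta-2\tau_j+2/J}$ of all pairs. So they contribute $\bigO(\ell^4N^{-\delta})$, and $\E Y^2\le1+o(1)$. It follows that $Y>0$ with probability tending to one. In that case some $y\in Q_{r/2}(x)$ satisfies
\[
\bar h_{s_J}(y)\le\bar h_{s_0}(y)-(\m-2\delta)\ell .
\]

If $\delta$ is small enough in terms of $\epsilon$, Corollary \ref{c:three}(b) with $v=0$ gives $\PP(|\bar h_s(y)|>\epsilon\ell/4)\le N^{-3}$ for $s\in\{s_0,r\}$ and all $y$. The function $\bar h_{s_0}$ is Lipschitz with a deterministic constant. By a union bound over lattice points, $\max|\bar h_{s_0}|$ and $|\bar h_r(x)|$ are at most $\epsilon\ell/4+C$ with probability tending to one. Since $\min_{Q_r(x)}h\le\bar h_{s_J}(y)+C$ by Lemma \ref{l:mean}, the claim follows.
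\end{proof}

\subsection{Many boxes}
Call a vertex \emph{primal} if both of its coordinates are odd. The primal vertices of the board form a grid of mesh $2$. Add to it a root, obtained by identifying the primal vertices on the lines $x_1=L$ and $x_2=L$. By Temperley's bijection \cite{KPW}, the tilings of the board correspond to the spanning trees $\cT$ of this graph. Under the bijection, each primal vertex is matched with the midpoint of the first edge on its path to the root. In particular $\cT$ is a uniform spanning tree.

We write $\cT\cap Q$ for the subgraph of $\cT$, \emph{without orientations}, induced on the primal vertices in $Q$. Let $k(x)$ be the number of components of $\cT\cap Q_{2r}(x)$ which meet $Q_{r+1}(x)$. The subgraph $\cT\cap Q_{2r}(x)$ does not determine the tiling near $x$, but it almost determines the height differences.

\begin{lemma}\label{l:local}
If $\cT\cap Q_{2r}(x)=\cT'\cap Q_{2r}(x)$, then the corresponding values of $\depth(x)$ differ by at most $Ck(x)$.
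\end{lemma}
\begin{proof}
Let $h,h'$ be the two height functions. Let $\gamma$ be a simple path in $\cT\cap Q_{2r}(x)$, seen as a path on the board. In either tiling, all vertices of $\gamma$ are matched along $\gamma$, except the one closest to the root. So a sequence of faces which follows $\gamma$ on its left crosses at most one dimer of each tiling. By \eqref{height}, $h-h'$ changes by at most $2$ between the two ends of this sequence.

Each face has exactly one primal corner. We have shown that $h-h'$ has bounded oscillation on the set of faces whose primal corner lies in a given component. At most $k(x)$ such sets cover the connected set $Q_r(x)$, and $h-h'$ changes by at most $1$ between adjacent faces. So its oscillation on $Q_r(x)$ is at most $Ck(x)$.
\end{proof}

\begin{proposition}\label{p:lift}
Let $D$, $H_N$ and $\Omega_N$ be as in Theorem \ref{thm1}, and let $\mu$ be a smooth probability density with compact support in the interior of $D$. For each $\epsilon>0$ there is $c>0$ such that, for large $N$,
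\[
\PP\big(\Omega_N\cap\{\la h_r,\mu\ra<H_N+(\m-\epsilon)\ell\}\big)\le e^{-c\ell^4}.
\]
\end{proposition}
\begin{proof}
We may assume $\epsilon<\m$. Fix a small $\eta>0$, and let $x\in L\operatorname{supp}\mu$. By Lemma \ref{l:mix}, we can choose $M$ with the following property. Whatever the state of the edges outside $Q_{Mr}(x)$, the conditional law of $\cT\cap Q_{2r}(x)$ is within total variation distance $\eta$ of its law under the wired tree of $Q_{Mr}(x)$. The same is then true of the unconditional law. By Lemma \ref{l:fin}, there is a constant $k_*$ such that $\PP(k(x)>k_*)\le2\eta$.

Say that $x$ is \emph{good} if $\cT$ coincides in $Q_{2r}(x)$ with some spanning tree for which $k(x)\le k_*$ and $\depth(x)\ge(\m-\epsilon/4)\ell$. This event depends only on $\cT\cap Q_{2r}(x)$. By Lemma \ref{l:depth}, it fails with probability at most $3\eta$. Its conditional failure probability, given the edges outside $Q_{Mr}(x)$, is therefore at most $5\eta$. By Lemma \ref{l:local}, every good $x$ satisfies $\depth(x)\ge(\m-\epsilon/2)\ell$.

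Let $\mathcal F$ be the set of points of $L\operatorname{supp}\mu$ which are not good. Put $d=3Mr$ and $\nu(y)=\#(\mathcal F\cap(y+d\Z^2))$. There are at most $2L^2/d^2$ points of $y+d\Z^2$ in $\Lambda$, and their squares $Q_{Mr}$ are disjoint. By successive conditioning,
\[
\E e^{\nu(y)}\le\big(1+5(e-1)\eta\big)^{2L^2/d^2}\le e^{18\eta L^2/d^2}.
\]
The average of $\nu(y)$ over $y\in[0,d]^2$ is $|\mathcal F|/d^2$, where $|\mathcal F|$ is the area. Jensen's and Markov's inequalities give
\[
\PP(|\mathcal F|\ge19\eta L^2)\le e^{-\eta L^2/d^2}\le e^{-c\ell^4}.
\]
On $\Omega_N$ we have $h_r(x)\ge H_N+\depth(x)$ for all $x\in L\operatorname{supp}\mu$. If in addition $|\mathcal F|<19\eta L^2$, then
\[
\la h_r,\mu\ra\ge H_N+(1-19\eta\|\mu\|_\infty)(\m-\epsilon/2)\ell .
\]
This exceeds $H_N+(\m-\epsilon)\ell$ when $\eta$ is small.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s:p1}
Write $\beta=\m+\theta>0$.

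\subsection{Lower bound}
Take $u$ as in \eqref{cap}, extend it to an odd function, and let $v=\pi(\beta+2\epsilon)u$. By \eqref{floor}, $\PP_{v_L}(\Omega_N)\to1$. Corollary \ref{c:three}(a), applied to $v$ and to $(1+\lambda)v$ with a small $\lambda>0$, shows that
\[
\PP_{v_L}\Big(X(v_L)>\big(\tfrac1\pi\cE(v)+\epsilon\big)\ell^2\Big)\le\exp\Big(\big(-\lambda\epsilon+\tfrac{\lambda^2}{2\pi}\cE(v)+o(1)\big)\ell^2\Big)\to0 .
\]
Consequently
\[
\PP(\Omega_N)=F(v_L)\,\E_{v_L}\big[e^{-X(v_L)}1_{\Omega_N}\big]\ge\exp\Big(-\big(\tfrac1{2\pi}\cE(v)+\epsilon+o(1)\big)\ell^2\Big).
\]
Letting $\epsilon\to0$ and optimizing over $u$, we obtain
\begin{equation}\label{lower}
\liminf_{N\to\infty}\ell^{-2}\log\PP(\Omega_N)\ge-\frac\pi2\beta^2\capa(D).
\end{equation}

\subsection{Upper bound and conditional profile}
For $g\in C_c^\infty((0,1)^2)$, let $U_g$ be the odd function on $\R^2/2\Z^2$ with $-\Delta U_g=g$ in the unit square. Let $\mu$ be as in Proposition \ref{p:lift}, and put $I=\cE(U_\mu)$. The supremum of $1/I$ over such $\mu$ is the capacity of the interior of $D$; to approach it, one mollifies the equilibrium measures of compact subsets. By assumption, this supremum is $\capa(D)$. Since $u_D=1$ on the support of $\mu$,
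\[
\cE(U_\mu/I-u_D)=\capa(D)-1/I .
\]
So $U_\mu/I\to u_D$ in $H_0^1$ along a maximizing sequence.

Fix $\tau\in\R$ and $\zeta\ge0$, and consider the event
\[
\mathcal A=\Big\{\tau\Big(\frac{\la h,g\ra}{\ell}-\beta\int u_Dg\Big)\ge|\tau|\zeta\Big\}.
\]
Let $v=\pi\big(\frac\beta IU_\mu*\varrho_{r/L}+\tau U_g\big)$. This function converges in $C^2$ as $N\to\infty$, and by Lemma \ref{l:mean},
\[
X(v_L)=\pi\ell\Big(\frac\beta I\la h_r,\mu\ra+\tau\la h,g\ra\Big)+\bigO(\ell).
\]
By Proposition \ref{p:lift}, outside an event of probability $e^{-c\ell^4}$, we have on $\Omega_N\cap\mathcal A$ that
\[
X(v_L)\ge\pi\ell^2\Big(\frac{\beta(\beta-\epsilon)}I+\tau\beta\int u_Dg+|\tau|\zeta-o(1)\Big).
\]
On the other hand, Corollary \ref{c:three}(a) gives
\[
\log F(v_L)=\frac{\pi\ell^2}2\Big(\frac{\beta^2}I+2\tau\beta\int\frac{U_\mu}{I}\,g+\tau^2\cE(U_g)+o(1)\Big).
\]
We apply Markov's inequality to $e^{X(v_L)}$. We then let $N\to\infty$, next $\epsilon\to0$, and finally $1/I\to\capa(D)$. The result is
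\begin{equation}\label{upper}
\limsup_{N\to\infty}\ell^{-2}\log\PP(\Omega_N\cap\mathcal A)\le-\frac\pi2\beta^2\capa(D)-\pi|\tau|\zeta+\frac\pi2\tau^2\cE(U_g).
\end{equation}
For $\tau=0$ the event $\mathcal A$ is certain, and \eqref{lower} and \eqref{upper} give \eqref{main1}. For $\zeta>0$ and small $\tau\ne0$ of either sign, the right-hand side of \eqref{upper} is strictly smaller than that of \eqref{lower}. This gives \eqref{main1b}. \qed

\section{Proof of Theorem \ref{thm2}}\label{s:p2}
By \eqref{height} and our normalization, the residue of $h(f)$ modulo $1$ depends only on $f$, and is invariant under translations by $2\Z^2$. Given a region $V$, consider the functions on its faces which have these residues, and whose increments \eqref{height} across the sides of the interior faces lie in $\{-\frac14,\frac34\}$. When their boundary values are those of $V$, these are exactly the height functions of its tilings \cite{Th}.

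Let $\PP_V^{g,H}$ be the uniform measure on such functions which equal $g$ on the boundary faces and are at least $H$ on the interior faces. Here $H$ is a function which may take the value $-\infty$. Conditioning $\PP_V^{g,H}$ on the heights off the interior faces of a smaller region gives a measure of the same type. The constraints on the increments are preserved by pointwise minima and maxima. So the Ahlswede--Daykin inequality \cite{AD} gives the stochastic domination
\begin{equation}\label{mono}
\PP_V^{g,H}\preceq\PP_V^{g',H'}\qquad\text{if }g\le g'\text{ and }H\le H',
\end{equation}
whenever both measures are defined. Below, $\Omega=\Omega(W,H_N)$.

\subsection{Upper bound}
Let $k=o(\ell)$ be a nonnegative integer larger than $H_N$ and than the boundary values of $V$, and let $n=\lceil(\m+\epsilon)\ell\rceil$. Let $h^\square$ be the height function of a uniform tiling of the board $V_N$. By \eqref{floor} with $v=0$, the event $E=\{h^\square\ge-n\text{ everywhere}\}$ has probability tending to one.

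Condition on $E$ and on the values of $h^\square$ off the interior faces of $V$. Then $h^\square+n+k$ has law $\PP_V^{g',k}$ on $V$, for some $g'\ge k$. By \eqref{mono}, it dominates $h$ conditioned on $\Omega$. Together with \eqref{L1}, this gives
\[
\E\big[(h(f)-n-k)_+\,\big|\,\Omega\big]\le\frac{\E|h^\square(f)|}{\PP(E)}=o(\ell),
\]
uniformly in $f$. As $\epsilon$ is arbitrary,
\begin{equation}\label{above}
\max_f\E\big[(h(f)/\ell-\m)_+\,\big|\,\Omega\big]\to0 .
\end{equation}

\subsection{Lower bound}
We first treat the board conditioned on $h\ge-1$ everywhere, and denote this measure by $\PP_N^+$. It is well defined, since the tiling by horizontal dominoes has $|h|\le\frac12$. Take $D=[\frac14,\frac34]^2$ and the level $-1$ in Theorem \ref{thm1}, and fix $\mu$ as in Proposition \ref{p:lift}. That proposition and \eqref{lower} show that, for each $\epsilon>0$,
\[
\PP\big(\la h_r,\mu\ra<(\m-\epsilon)\ell\,\big|\,\Omega_N\big)\to0 .
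\]
By \eqref{mono}, the same holds under $\PP_N^+$. Since $h\ge-1$ under this measure, $\E_N^+\la h_r,\mu\ra\ge(\m-o(1))\ell$. The left-hand side is a convex combination of the numbers $\E_N^+h(f)$. So there is a face $f_N^*$ with $\E_N^+h(f_N^*)\ge(\m-o(1))\ell$. Combining this with \eqref{above} for $V=V_N$, we get
\begin{equation}\label{star}
\frac{h(f_N^*)}{\log N}\to\m\qquad\text{in probability under }\PP_N^+ .
\end{equation}

Now let $V$ be general, and put $n=\lfloor n_N/10\rfloor$. Translate the board $V_n$ by a vector of $2\Z^2$ so that the image of $f_n^*$ touches $f_N$. All faces of the translated board are interior faces of $V$ and belong to $W$. On $\Omega$, the heights on its boundary faces are therefore at least $H_N$. We condition on the heights off its interior faces and apply \eqref{mono}. This shows that, on the translated board, $h$ conditioned on $\Omega$ dominates $\lfloor H_N\rfloor-1$ plus a sample of $\PP_n^+$.

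Since $H_N=o(\ell)$ and $\log n\sim\ell$, \eqref{star} implies that $\PP(h(f_N)\le(\m-\epsilon)\ell\,|\,\Omega)\to0$ for each $\epsilon>0$. With \eqref{above}, this proves \eqref{main2}. \qed

\appendix
\section{Estimates for the uniform spanning tree}
We use three standard facts about the uniform spanning tree of a finite graph; see \cite{BLPS}.
\begin{itemize}
\item The probability that an edge is in the tree is the effective resistance between its endpoints.
\item Identifying vertices makes the tree stochastically smaller, as a set of edges \cite{FM}.
\item Given the paths to the root from a set of vertices, the path from another vertex to their union (including the root) is a loop-erased random walk \cite{Wil}.
\end{itemize}
Let $M\ge10$ be fixed, write $Q_s=Q_s(x)$, and assume that $Q_{2Mr}\subset\Lambda$. The \emph{free} tree is the uniform spanning tree of the primal grid in $Q_{Mr}$. The \emph{wired} tree is that of the same grid with all its boundary vertices identified to a root.

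\subsection{Uniform mixing}
\begin{lemma}\label{l:mix}
Condition on the state of all primal edges not contained in $Q_{Mr}$. Then the law of $\cT\cap Q_{2r}$ is within total variation distance $C/M^2$ of its law under the wired tree, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
The conditional law in $Q_{Mr}$ is that of the uniform spanning tree of the grid with some boundary vertices identified. It thus lies stochastically between the wired and the free tree. Using a monotone coupling with the wired tree, we see that the distance is at most
\[
\sum_{e\subset Q_{2r}}\big(\PP^{\rm free}(e\in\cT)-\PP^{\rm wired}(e\in\cT)\big).
\]
It suffices to show that each term is $\bigO((Mr)^{-2})$.

Let $e=yy'$, and let $U$ be the potential of a unit current from $y$ to $y'$ in the infinite grid. Its energy is $U(y)-U(y')=\frac12$. By the asymptotics of the potential kernel \cite[Theorem 4.4.4]{LL}, at distance $t$ from $e$ we have $U=\bigO(t^{-1})$ and $\nabla U=\bigO(t^{-2})$. Cutting off $U$ at a distance of order $Mr$ therefore increases its energy by at most $C(Mr)^{-2}$. By Dirichlet's principle, $\PP^{\rm wired}(e\in\cT)\ge\frac12-C(Mr)^{-2}$. The planar dual of a free tree is a wired tree, so the same estimate gives $\PP^{\rm free}(e\in\cT)\le\frac12+C(Mr)^{-2}$.
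\end{proof}

\subsection{Number of components}
The next argument is due to Schramm \cite{Sch}; see also \cite{BLR}.

\begin{lemma}\label{l:fin}
For each $\eta>0$ there is $k_*=k_*(\eta,M)$ such that $\PP^{\rm wired}(k(x)>k_*)\le\eta$ for all large $r$.
\end{lemma}
\begin{proof}
Choose increasing sets $\mathcal N_j$ of primal vertices such that $\mathcal N_j$ is $C2^{-j}r$-dense in $Q_{Mr}$ and has at most $CM^24^j$ points. The sequence stops, with the set of all vertices, when $2^{-j}r$ is of order one. Let $\cT_j$ be the union of the root and of the paths from $\mathcal N_j$ to the root.

Every point is within distance $C2^{-j}r$ of a path of $\cT_{j-1}$ which runs to the boundary. So each time a random walk moves a distance $C'2^{-j}r$, it hits $\cT_{j-1}$ with probability at least $c>0$. Consequently, the path from a point of $\mathcal N_j$ to $\cT_{j-1}$ has diameter larger than $2^{-j/2}r$ with probability at most $C\exp(-c2^{j/2})$. Take a union bound over $\mathcal N_j$ and over $j>j_0$. If $j_0=j_0(\eta,M)$ is large, then with probability at least $1-\eta/2$ every vertex is joined to $\cT_{j_0}$ by a path of diameter at most $\sum_{j>j_0}2^{-j/2}r\le r/4$.

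On this event, each component counted by $k(x)$ contains a vertex of $\cT_{j_0}\cap Q_{3r/2}$. Hence $k(x)$ is at most the total number of visits to $Q_{3r/2}$, separated by exits from $Q_{2r}$, made by the paths from $\mathcal N_{j_0}$ to the root. Each such path is a loop-erased walk, and makes no more visits than the walk which generates it. After each exit from $Q_{2r}$, this walk reaches the root before returning to $Q_{3r/2}$ with probability at least $c(M)>0$. The expected total is thus bounded in terms of $M$ and $j_0$, and Markov's inequality concludes the proof.
\end{proof}

\end{document}
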